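\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.05in]{geometry}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\fd{{\mathfrak d}}
\def\fp{{\mathfrak p}}
\def\fD{{\mathfrak D}}
\def\Sp{{\rm Sp}}
\def\Sym{{\rm Sym}}
\def\Nm{{\rm N}}
\def\Ht{{\rm ht}}
\def\cont{{\rm cont}}
\def\disc{{\rm disc}}
\def\adj{{\rm adj}}
\def\sol{{\rm sol}}
\def\locsol{{\rm loc\:sol}}
\def\fail{{\rm fail}}
\def\tot{{\rm tot}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Almost all locally soluble hyperelliptic curves with a given cubic branch point fail the Hasse principle}
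\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an irreducible binary cubic form $g$ over $\Z$ and an odd integer $n\geq 3$. We prove that the curve $z^2=g(x,y)h(x,y)$ has no rational point for $100\%$ of the integral binary forms $h$ of degree $n$, ordered by the size of their coefficients. A positive proportion of these curves have points over every completion of $\Q$, so $100\%$ of the locally soluble ones fail the Hasse principle. The result is unconditional and holds in each fixed genus at least two. Over $\overline\Q$ the family contains every hyperelliptic curve of that genus, and over $\Q$ each of its members has a divisor of degree one.
\end{abstract}

\section{Introduction}

A conic over $\Q$ with a point over every completion of $\Q$ has a rational point. For curves of positive genus this local-global principle breaks down, as Lind~\cite{Lind}, Reichardt~\cite{Reichardt}, and Selmer~\cite{Selmer} discovered. How often does it break down when the curve is chosen at random?

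The expected answer depends on the geometry. Poonen and Voloch~\cite{PV} conjectured that almost all Fano hypersurfaces satisfy the Hasse principle, and that almost no hypersurface of general type has a rational point. The first prediction is now a theorem of Browning, Le Boudec, and Sawin~\cite{BLS} and Browning and Zanoli~\cite{BZ}. Plane cubics lie between the two regimes, and Bhargava~\cite{cubics} proved that for them failure of the principle and solubility both have positive lower density. Curves of genus at least two are of general type, so there one expects the principle to fail for $100\%$ of the locally soluble curves.

The strongest evidence concerns the hyperelliptic curves
\begin{equation}\label{hyp}
z^2=f(x,y),
\end{equation}
where $f$ is an integral binary form of degree $2k+2$ and $k$ is the genus. Poonen and Stoll~\cite{PS1} showed that a positive proportion of them are locally soluble. Bhargava~\cite{most} showed that the upper density of the soluble ones is $o(2^{-k})$ as $k\to\infty$. Bhargava, Gross, and Wang~\cite{BGW} showed that a positive proportion of the locally soluble ones have no point of odd degree. Curves with a marked rational point are treated in \cite{PS2,SW}. In a fixed genus, all these theorems leave a positive proportion of the curves undecided. Indeed, the argument of \cite{most} bounds the average size of a $2$-Selmer set, and this average is expected to be positive (see \cite[Remark~18]{most} and the experiments of Bruin and Stoll~\cite{BrSt}).

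In this article we reach $100\%$, in every fixed genus $k\geq2$, for the curves (\ref{hyp}) that are branched at a given cubic point of $\P^1$. Any three points of $\P^1$ can be moved to any other three, so this condition does not restrict the moduli of the curves over $\overline\Q$. The curves all have rational divisors of degrees $2$ and $3$, and hence of degree $1$. The obstruction of \cite{BGW} is therefore absent from every one of them.

\subsection{Main results}

Throughout, $g\in\Z[x,y]$ is a cubic form that is irreducible over $\Q$, and $n=2k-1$ with $k\geq2$. Let $V$ be the space of binary forms of degree $n$. To $h\in V(\Z)$ we attach the curve
\begin{equation}\label{curve}
z^2=g(x,y)\,h(x,y),
\end{equation}
which has genus $k$ when $gh$ is separable. Call $h$ {\it soluble} if (\ref{curve}) has a rational solution with $(x,y)\neq(0,0)$, and {\it locally soluble} if it has such a solution over each completion of $\Q$.

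We count as in \cite{cubics}. Let $B\subset V(\R)$ be the closure of a bounded open neighbourhood of the origin. Write $N_\tot(t,B)$ for the number of $h\in V(\Z)\cap tB$. Write $N_\sol(t,B)$, $N_\locsol(t,B)$, and $N_\fail(t,B)$ for the number of these that are soluble, locally soluble, and locally soluble but not soluble.

\begin{theorem}\label{main}
For every $g$, $k$, and $B$ as above,
$$\lim_{t\to\infty}\frac{N_\sol(t,B)}{N_\tot(t,B)}=0.$$
\end{theorem}

Local obstructions do not account for this:

\begin{theorem}\label{main2}
For every $g$, $k$, and $B$ as above,
$$\liminf_{t\to\infty}\frac{N_\locsol(t,B)}{N_\tot(t,B)}>0
\qquad\mbox{and}\qquad
\lim_{t\to\infty}\frac{N_\fail(t,B)}{N_\locsol(t,B)}=1.$$
\end{theorem}

In genus at least three the cubic factor need not be fixed.

\begin{corollary}\label{cor}
Let $k\geq3$. Order the integral binary forms $f$ of degree $2k+2$ having an irreducible cubic factor by the largest absolute value of their coefficients. Then a positive proportion of the curves $z^2=f(x,y)$ are locally soluble, and $100\%$ of these fail the Hasse principle.
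\end{corollary}

\subsection{Method of proof}

The proof is a descent by $2$-coverings. Its extra strength comes from the primes dividing the resultant of $g$ and $h$. Modulo such a prime two branch points of (\ref{curve}) collide, and a rational point either reduces to the resulting singular point or does not. A rational point thus splits the resultant, up to a bounded factor, as a product $dd'$. We show that each prime of $d$ imposes two quadratic residue conditions on the descent data, and each prime of $d'$ imposes one. Since $\frac14+\frac12<1$, and the resultant usually has many prime factors, one may hope that usually no splitting survives. The effect of primes of this kind on Selmer {\it groups} is studied in \cite{KS,Oller}.

To justify this hope we must count the descent data. In \cite{most} they are pencils of integral quadrics. Here the corresponding pencils have denominators, which may be as large as $t^3$. We use a different model. A rational point gives a Lagrangian subspace $W_0$ of $\Q^{2n}$ and a Lagrangian subspace $W$ of $F^{2n}$, where $F$ is the cubic field defined by $g$. The cross-ratio of $W_0$ with the three conjugates of $W$ recovers $h$. After reduction by $\Sp_{2n}(\Z)$, the heights of $W_0$ and $W$ are at most about $t/\sqrt d$ and $\sqrt d$, however large the rational point may be. The construction is in Section~2.

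In Section~3 we count such pairs in the cusp, one Schubert cell at a time, by the unipotent averaging familiar from constant terms of Eisenstein series. This gives about $t^{n+1}$ orbits for each dyadic range of $d$, which is as many as there are forms $h$. In Section~4 we prove a large sieve inequality on the Lagrangian Grassmannian, in the spirit of Serre's treatment of conics~\cite{SerreBr}. In the main range it saves a factor $(\log d)^{5/4}$. Because $5/4>1$, the dyadic ranges can then be summed, and we do this in Section~5.

\subsection{Conjectures}

Our results fall short of the following statement, which is expected by analogy with \cite{PV} (cf.\ \cite{BrSt}).

\begin{conjecture}
For each $k\geq2$, the curve $(\ref{hyp})$ has no rational point for $100\%$ of all integral binary forms $f$ of degree $2k+2$.
\end{conjecture}

The multiples of $g$ form a linear subspace of codimension three among all $f$, and our saving comes entirely from the factorization of $f$. We do not see how to remove this restriction. Nor does the method determine the exact proportions conjectured in \cite{cubics} for curves of genus one.

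\section{A rational point gives rise to a pair of Lagrangian subspaces satisfying many quadratic residue conditions}

For Theorem~\ref{main} we may take $B=[-1,1]^{n+1}$. Let $g_0=g(1,0)$, let $\alpha$ be a root of $g(x,1)$, and let $\OO$ be the ring of integers of $F=\Q(\alpha)$. Put
$$w=(g_0\alpha,g_0)\in\OO^2,\qquad \rho=h(w),\qquad R=|\Nm(\rho)|.$$
Let $L$ be an integer exceeding every prime factor of $2g_0\,\disc(g)$. A prime of $\Z$ or $\OO$ is {\it large} if its residue characteristic exceeds $L$, and {\it small} otherwise. We call $h\in V(\Z)\cap tB$ {\it good} if
\begin{itemize}
\item[(G1)] $h$ is irreducible, and $|\sigma(\rho)|\geq t/L$ for every embedding $\sigma:F\to\C$;
\item[(G2)] $p^2\nmid R$ for all large $p$, and $p^L\nmid R$ for all small $p$.
\end{itemize}

\begin{lemma}\label{good}
The upper density of the forms that are not good tends to $0$ as $L\to\infty$.
\end{lemma}

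\begin{proof}
Reducible forms have density zero. The linear map $h\mapsto\rho$ has rank $3$, so each value of $\rho$ is taken $O(t^{n-2})$ times, and it suffices to count values of $\rho$. All conjugates of $\rho$ are $O(t)$. The inequality in (G1) fails for $O(t^3/L)$ values once $t$ is large. Among the remaining values, each ideal has $O(\log^2L)$ generators. An ideal whose norm is divisible by $p^j$ is divisible by one of the $O(j^2)$ ideals of norm $p^j$, $p^{j+1}$, or $p^{j+2}$. So there are $O(j^2t^3/p^j)$ such ideals of norm $O(t^3)$, and (G2) fails for $O(t^3\log^2L/L)$ of the remaining values.
\end{proof}

From now on $L$ is fixed, and implied constants may depend on $g$, $n$, and $L$. For good $h$ we have $R\asymp t^3$, and the part of $R$ composed of small primes is bounded. Any rational integer dividing $\rho$, such as the content of $h$, is bounded and has only small prime factors.

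We next fix some linear algebra. Let $\Lambda=\Z^{2n}$ carry the standard symplectic form $(\,,\,)$. Let $f_1,\dots,f_n,f_1^*,\dots,f_n^*$ be a symplectic basis, with $(f_i,f_j^*)=\delta_{ij}$. For a symmetric $n\times n$ matrix $X$, the vectors $f_j^*+\sum_iX_{ij}f_i$ span a Lagrangian $\Gamma(X)$. We write $[X]$ for their exterior product, a Pl\"ucker vector of $\Gamma(X)$. For $n$-vectors $\omega,\omega'$, define $\langle\omega,\omega'\rangle$ by
$$\omega\wedge\omega'=\langle\omega,\omega'\rangle\,f_1^*\wedge\dots\wedge f_n^*\wedge f_1\wedge\dots\wedge f_n.$$
Let $T_{v,a}$ be the transvection $u\mapsto u+a(v,u)v$, and define a quadratic form $Q_{\omega,\omega'}$ by
$$\langle\omega,T_{v,a}\,\omega'\rangle=\langle\omega,\omega'\rangle+a\,Q_{\omega,\omega'}(v).$$
Both constructions are bilinear in $(\omega,\omega')$, defined over $\Z$, and independent of the symplectic basis. If $v=\sum v_if_i$, then $T_{v,a}[X']=[X'+avv^{\rm T}]$. Hence
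\begin{equation}\label{graph}
\langle[X],[X']\rangle=\det(X'-X),\qquad Q_{[X],[X']}\Bigl(\sum v_if_i\Bigr)=v^{\rm T}\adj(X'-X)\,v.
\end{equation}
For a symmetric matrix $M$ of corank one, let $\disc(M)$ be the determinant of its nondegenerate part, modulo squares. Then $\adj(M)=c\,u_0u_0^{\rm T}$, where $u_0$ spans the kernel and $c$ represents $\disc(M)$.

\begin{lemma}\label{rankone}
Over a field of characteristic not $2$, suppose that two Lagrangians with Pl\"ucker vectors $\omega,\omega'$ meet in the line spanned by $u$. Then $Q_{\omega,\omega'}(v)=c\,(v,u)^2$ for some $c\neq0$. If $\omega=[X]$ and $\omega'=[X']$, and $u_0$ is the vector of $f^*$-coordinates of $u$, then $\adj(X'-X)=c\,u_0u_0^{\rm T}$.
\end{lemma}

\begin{proof}
After scaling and changing the basis, we may assume that $\omega=[0]$ and $\omega'=[{\rm diag}(0,m_2,\dots,m_n)]$ with all $m_i\neq0$. Both contain the factor $f_1^*$. So the only surviving term of $\omega\wedge T_{v,a}\,\omega'$ is the one in which this factor of $\omega'$ is replaced by $a(v,f_1^*)v$. It gives $Q_{\omega,\omega'}(v)=m_2\cdots m_n(v,f_1^*)^2$. The last assertion follows from (\ref{graph}).
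\end{proof}

Over a number field, $\cont(\omega)$ denotes the fractional ideal generated by the coordinates of $\omega$. The {\it denominator} of a symmetric matrix $X$ is the integral ideal $\fD(X)=\cont([X])^{-1}$. It is the common denominator of all the minors of $X$, and it depends only on $X$ modulo integral matrices.

A large prime $\fp$ of $\OO$ of degree one, lying over $p$, gives an embedding $F\to\Q_p$. We denote it by the subscript $1$, and the other two embeddings into $\overline\Q_p$ by the subscripts $2$ and $3$. These two either land in $\Q_p$ or are conjugate embeddings into its unramified quadratic extension. The determinants $\det(w_i,w_j)$, for $i\neq j$, are units. We set $\iota=\det(w_2,w_3)$.

\begin{theorem}\label{construct}
Let $h$ be good and soluble. A solution of $(\ref{curve})$ determines a factorization $\fd\fd'$ of the part of $(\rho)$ composed of large primes. Put $d=\Nm\fd$ and $d'=\Nm\fd'$, so that $dd'\asymp t^3$. There are Lagrangians $W_0\subset\Lambda\otimes\Q$ and $W\subset\Lambda\otimes F$, with Pl\"ucker vectors $\omega_0$ and $\omega$, having the following properties.
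\begin{itemize}
\item[{\rm(a)}] The vector $\omega_0$ is integral and its content divides $\rho$. The ideal $\cont(\omega)$ has even valuation at all large primes. The ideal $\langle\omega_0,\omega\rangle\cont(\omega)^{-1}$ divides $(\rho)$, and equals $\fd'$ at the large primes.
\item[{\rm(b)}] Let $\fp\mid p$ be large and of degree one. Scale $\omega$ by a square so that its content is prime to $p$. If $p\mid\langle\omega_0,\omega_1\rangle$, then $Q_{\omega_0,\omega_1}$ takes a value in $(-1)^{k-1}\Z_p^{\times2}$ on $\Lambda$.
\item[{\rm(c)}] With the same scaling, suppose $p\mid\langle\omega_2,\omega_3\rangle$. Then $Q_{\omega_2,\omega_3}$ takes a value in $(-\iota^2)^{k-1}\Z_p^{\times2}$ on $\Lambda$, and $\langle\omega_1,\omega_2\rangle\langle\omega_1,\omega_3\rangle$ is a square in $\Q_p$.
\item[{\rm(d)}] The space $W_0$ and the three conjugates of $W$ are pairwise transverse. If $0<a<n$, no rational subspace of dimension $2a$ meets all four of them in dimension $a$. The $\Sp_{2n}(\Z)$-orbit of $(W_0,W)$ determines $h$ up to $O(1)$ possibilities, and the stabilizer of the pair has order at most $2^n$.
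\item[{\rm(e)}] Some $\Sp_{2n}(\R)$-translate of the standard Euclidean norm satisfies
$$\|\omega_0\|\asymp t/\sqrt d,\qquad \Nm(\cont(\omega))^{-1}\prod_{\sigma:F\to\C}\|\sigma\omega\|\asymp\sqrt d.$$
\end{itemize}
\end{theorem}

\begin{proof}
Take a primitive $P\in\Z^2$ with $g(P)h(P)$ a square. As $g$ and $h$ are irreducible, we have $h(P)=es^2$ and $g(P)=es'^2$ with nonzero integers $e,s,s'$, where $e$ is squarefree. Let $\eta=\det(P,\cdot\,)$, and let $\xi$ be an integral linear form with $\xi(P)=1$. Write $h=\sum_{i=0}^nh_i\xi^{n-i}\eta^i$, so that $h_i\in\Z$ and $h_0=es^2$. Put $\beta=\eta(w)$ and $\tau=\xi(w)/\beta$. Then
\begin{equation}\label{beta}
\Nm(\beta)=g_0^2\,g(P),\qquad w\equiv\xi(w)P,\qquad \rho\equiv es^2\xi(w)^n,
\end{equation}
the congruences being modulo $\beta$.

Let $\fp\mid p$ be a large prime dividing $\beta$. Since $g$ is separable modulo $p$, (\ref{beta}) shows that $\fp$ has degree one and that no other prime over $p$ divides $\beta$. So $v_\fp(\beta)=v_p(g(P))$. Let $\fd$ be the product of the large primes at which $\beta$ has odd valuation. Its norm $d$ is the product of the large primes dividing $e$, so $d\asymp|e|$. By (\ref{beta}) we have $\fd\mid\rho$, and this defines $\fd'$. The ideal $\fd'$ is prime to $\beta$. Indeed, a common prime $\fp$ would have $v_\fp(\beta)\geq2$, $p\nmid e$, and $p\mid s$, whence $\fp^2\mid\rho$, contrary to (G2).

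We use the standard symmetric determinantal representation of a form of odd degree (compare the distinguished orbits of \cite{BG} and \cite[\S2]{most}). The quadratic form
$$\sum_{i=1}^k(h_{2i-2}\,\xi+h_{2i-1}\,\eta)\,u_i^2+2\sum_{i=1}^{k-1}u_{k+i}\,(\eta u_i-\xi u_{i+1})$$
in $u_1,\dots,u_n$ has determinant
$$(-1)^{k-1}\sum_{i=1}^k(h_{2i-2}\,\xi+h_{2i-1}\,\eta)(\xi^{k-i}\eta^{i-1})^2=(-1)^{k-1}h.$$
Its principal minor omitting $u_k$ is $(-1)^{k-1}\eta^{n-1}$. Replace $u_1$ by $u_1/s$, and write the matrix of the resulting form as $\xi A+\eta C$. Then $A$ is the orthogonal sum of $(e)$ and an integral matrix of determinant $(-1)^{k-1}$, and every minor of $C$ has denominator dividing $s^2$. We define
$$W_0=\Gamma(-C),\quad\omega_0=s^2[-C],\qquad W=\Gamma(\tau A),\quad\omega=[\tau A].$$

The vector $\omega'=\beta^n\omega$ is the exterior product of the integral vectors $\beta f_j^*+\xi(w)\sum_iA_{ij}f_i$. The first of these is $\beta f_1^*+e\,\xi(w)f_1$, and the shape of $A$ shows that $\cont(\omega')$ equals $\fd$ at the large primes. By (\ref{graph}), for distinct embeddings $i,j$ of $F$,
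\begin{equation}\label{pairings}
\langle\omega_0,\omega'\rangle=(-1)^{k-1}\rho,\qquad \langle\omega'_i,\omega'_j\rangle=(-1)^{k}\,e\det(w_i,w_j)^n.
\end{equation}
This proves (a), because $n$ is odd.

In (b), the hypothesis means that $\fp\mid\fd'$. Then $\beta$ and $\cont(\omega)$ are units at $\fp$, so the scaling multiplies $\omega_1$ by the square of a unit. Before scaling, (\ref{graph}) and the minor computed above give $Q_{\omega_0,\omega}(f_k)=(-1)^{k-1}$. Here we use $k\geq2$.

In (c), the hypothesis and (\ref{pairings}) force $\fp\mid\fd$. For if $p\nmid e$ the pairing is a unit, and if another prime over $p$ divides $\fd$, then the factor $p$ of $e$ disappears on removing the content of $\omega'$. Thus $\beta_2$ and $\beta_3$ are units, and $\tau_3-\tau_2\in\iota\Z_p^\times$. The scaling multiplies $Q_{\omega_2,\omega_3}$ by an element of $\Z_p^{\times2}$, and before scaling
$$Q_{\omega_2,\omega_3}(f_1)=(-1)^{k-1}(\tau_3-\tau_2)^{n-1}.$$
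This gives the first assertion. Next, (\ref{beta}) gives $\det(w_1,w_j)\equiv\xi(w_1)\beta_j\pmod p$ for $j=2,3$. Therefore
\begin{equation}\label{spin}
\det(w_1,w_2)\det(w_1,w_3)/(\beta_2\beta_3)\in\Z_p^{\times2}\qquad\mbox{whenever }\fp\mid\fd.
\end{equation}
By (\ref{pairings}), this number has the same square class as $\langle\omega_1,\omega_2\rangle\langle\omega_1,\omega_3\rangle$.

For (d) and (e), identify $\Q^2\otimes\Q^n$ with $\Lambda\otimes\Q$ by
$$z\otimes u\mapsto\eta(z)\sum_j u_jf_j^*+\xi(z)\sum_i(Au)_if_i.$$
The symplectic form becomes $\det\otimes A$, and $W=w\otimes F^n$. Let $\theta_1,\dots,\theta_n\in\C^2$ be unit vectors representing the roots of $h$. The kernels $U_j$ of $\xi(\theta_j)A+\eta(\theta_j)C$ are $A$-orthogonal lines spanning $\C^n$, and $W_0\otimes\C=\bigoplus\theta_j\otimes U_j$. Thus $\Lambda\otimes\C$ is a sum of $n$ symplectic planes. In the $j$th plane our four Lagrangians are the four distinct lines $\theta_j,w_1,w_2,w_3$, where the $w_i$ now denote the complex conjugates of $w$ under the three embeddings of $F$. In particular they are pairwise transverse.

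Project $W_0$ to $W_1$ along $W_2$, and then back to $W_0$ along $W_3$. The resulting endomorphism has the eigenlines $\theta_j\otimes U_j$. Its eigenvalues are the cross-ratios of $(\theta_j,w_1,w_2,w_3)$, which are distinct. They determine $h$ up to a scalar, and the content of $h$ is bounded. An automorphism of the pair preserves each plane and the four lines in it, so it acts there by $\pm1$. Suppose that a rational subspace $I$ of dimension $2a$ meets all four Lagrangians in dimension $a$. Then $I$ is the sum of any two of the intersections, so $I\cap W_0$ is stable under the endomorphism and is a sum of eigenlines. These are permuted transitively by the Galois group, so $a=0$ or $a=n$. This proves (d).

Finally, the $U_j$ decompose $(\R^n,A)$ into lines with forms $\pm x^2$ and planes with form ${\rm Re}(z^2)$. Give $\R^n$ the corresponding standard norm, and $\R^2\otimes\R^n$ the product norm. This norm has an orthonormal symplectic basis, and the $n$ complex planes are orthogonal for it. By (G1) we have $\prod_j|\det(\theta_j,w_i)|\asymp|\rho_i|/t\asymp1$, so every factor is $\asymp1$. The four Lagrangians are therefore uniformly transverse, and (\ref{pairings}) yields $\|\omega_0\|\|\omega_i'\|\asymp t$ and $\|\omega_i'\|\|\omega_j'\|\asymp d$ for $i\neq j$. Hence $\|\omega_i'\|\asymp\sqrt d$. Since $\Nm(\cont(\omega'))\asymp d$, this proves (e).
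\end{proof}

We now write (b) and (c) in an arbitrary symplectic basis of $\Lambda$. Suppose that $W=\Gamma(X)$ in this basis, and write $\omega=\gamma[X]$. By (a), the valuations of $\gamma$ and $\fD(X)$ have the same parity at all large primes. So $\fD(X)$ determines $\gamma\in F^\times/F^{\times2}$ up to $O(1)$ possibilities. Likewise, if $W_0=\Gamma(Y)$ and $\omega_0=\gamma_0[Y]$, then $\fD(Y)$ determines $\gamma_0$ up to $O(1)$ possibilities.

Let $\fp\mid p$ be large and of degree one, with $p$ prime to $\fD(X)$. Scale $\gamma$ by a square to make it a unit at $p$. Lemma~\ref{rankone} and Theorem~\ref{construct} give the following conditions.
\begin{itemize}
\item[(A)] If $S=(X_3-X_2)/\iota\in\Sym_n(\Z_p)$ has corank one modulo $p$, then both
$$(-1)^{k-1}\gamma_2\gamma_3\,\disc(S)\quad\mbox{and}\quad\gamma_2\gamma_3\det(X_2-X_1)\det(X_3-X_1)$$
are squares in $\F_p$.
\item[(B)] If $W_0=\Gamma(Y)$ with $p\nmid\fD(Y)$, and $X_1-Y$ has corank one modulo $p$, then the element $(-1)^{k-1}\gamma_0\gamma_1\,\disc(X_1-Y)$ is a square in $\F_p$.
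\end{itemize}
For (A), note that the line $\Gamma(X_2)\cap\Gamma(X_3)$ modulo $p$ is defined over $\F_p$. The nonzero values of $Q_{\omega_2,\omega_3}$ on $\Lambda/p\Lambda$ therefore lie in one square class of $\F_p$.

Let $r(p)$ be the number of primes of degree one over $p$. We have $\sum_{p\leq x}r(p)/p=\log\log x+O(1)$.

\begin{lemma}\label{density}
Fix $\gamma$, $\gamma_0$, and $Y$, and let $p$ be large. The proportion of $X\in\Sym_n(\OO/p)$ violating {\rm(A)} at some $\fp\mid p$ is $\kappa\,r(p)/p+O(p^{-3/2})$ with $\kappa=3/4$. If $p\nmid\fD(Y)$, the same holds for those violating {\rm(A)} or {\rm(B)}, with $\kappa=5/4$. If instead $X$ is fixed, then for all but finitely many $p$ the same holds for the $Y\in\Sym_n(\F_p)$ violating {\rm(B)}, with $\kappa=1/2$.
\end{lemma}

\begin{proof}
As $n\geq3$, the symmetric matrices over $\F_p$ of corank one and given discriminant have density $1/(2p)+O(p^{-2})$. This is the density of failure of (B) at one $\fp$.

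In (A), the matrix $S$ is uniformly distributed, and $X_1$ is independent of $(X_2,X_3)$. The symmetric determinant is absolutely irreducible. So when $X_2\neq X_3$, the polynomial $X_1\mapsto\det(X_2-X_1)\det(X_3-X_1)$ is not a constant times a square. By the Lang--Weil estimate it takes values in each square class with density $1/2+O(p^{-1/2})$. Thus (A) fails at one $\fp$ with density $3/(4p)+O(p^{-3/2})$.

The various failures lie on distinct irreducible hypersurfaces of bounded degree, so their overlaps have density $O(p^{-2})$.
\end{proof}

Condition (B) needs a substitute when $W_0$ is the Lagrangian at infinity. Let $\nu(\fa)$ be the number of prime factors of an ideal $\fa$.

\begin{lemma}\label{poles}
Consider the pairs of Theorem~$\ref{construct}$, in bases for which $W_0$ is the span of $f_1,\dots,f_n$. Then $W=\Gamma(X)$, and the matrices $X$ with $\fD(X)=\fa$ lie in $O(2^{-\nu(\fa)}\Nm\fa^n)$ classes modulo $\Sym_n(\OO)$.
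\end{lemma}

\begin{proof}
Transversality shows that $W$ is a graph. Here $\omega_0=\gamma_0f_1\wedge\dots\wedge f_n$ with $\gamma_0$ a bounded integer. By Theorem~\ref{construct}(a), $\fa$ is $\fd'$ times an ideal of bounded norm. So at each $\fp\mid\fd'$ the matrix $X$ has a simple pole with residue of rank one, and $W_0$ and $W$ meet in a line modulo $\fp$. For $v=\sum v_jf_j^*$ the definition of $Q$ gives
$$Q_{\omega_0,\omega}(v)=-\langle\omega_0,\omega\rangle\,v^{\rm T}Xv=\gamma_0\gamma\,v^{\rm T}Xv.$$
By Lemma~\ref{rankone} and Theorem~\ref{construct}(b), the square class represented by the residue is determined by $\gamma_0$ and the class of $\gamma$. This leaves $(p^n-1)/2$ possible residues at $\fp$.
\end{proof}

The points with bounded $d'$ can be dealt with at once.

\begin{lemma}\label{smalld}
For fixed $K$, only $o(t^{n+1})$ good forms have a solution with $d'\leq K$.
\end{lemma}

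\begin{proof}
The element $\beta\rho$ has even valuation at the large primes not dividing $\fd'$. Its square class therefore lies in a finite set depending on $K$ and $L$, and we fix this class. Let $p>\max(K,L)$ split completely in $F$, and suppose $\fp\mid p$ divides $\rho$. Then $\fp\mid\fd$, and (\ref{spin}) prescribes the square class of the unit $\rho_2\rho_3$ modulo $p$. The map $h\mapsto\rho$ is onto $\OO/p$, so $h$ must avoid a set of residues modulo $p$ of density $\gg1/p$. The sum of these densities diverges.
\end{proof}

\section{Apart from two exceptional positions, few pairs of Lagrangians lie deep in the cusp}

Let $\lambda$ run over the sequences of powers of $2$ with $\lambda_1\leq\dots\leq\lambda_n\leq\lambda_{n+1}=1$. Let $\|\cdot\|_\lambda$ be the norm for which the standard symplectic basis is orthogonal, with $\|f_i\|_\lambda=\lambda_i$ and $\|f_i^*\|_\lambda=\lambda_i^{-1}$. For a Lagrangian $W$ over a number field $E$, with Pl\"ucker vector $\omega$, put
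$$\Ht_\lambda(W)=\Nm(\cont(\omega))^{-1}\prod_{\sigma:E\to\C}\|\sigma\omega\|_\lambda.$$
Also put
$$\delta(\lambda)=\prod_{i=1}^n\lambda_i^{2(n+1-i)}=\prod_{j=1}^n(\lambda_j/\lambda_{j+1})^{j(2n+1-j)}.$$

By Siegel's reduction theory, an element of $\Sp_{2n}(\Z)$ carries the norm of Theorem~\ref{construct}(e) to within a bounded factor of some $\|\cdot\|_\lambda$. The translated pair satisfies
\begin{equation}\label{heights}
\Ht_\lambda(W)\leq H,\qquad\Ht_\lambda(W_0)\asymp t/H,
\end{equation}
where $H\asymp\sqrt d$ is a power of $2$. Note that $d'\asymp t^3/H^2$.

We may translate further by products of integral root elements, taken in a fixed order, with entries at most $\lambda_j/\lambda_i$ for the roots $f_j\mapsto f_i$ ($i<j$), and at most $(\lambda_i\lambda_j)^{-1}$ for the roots $f_j^*\mapsto f_i$ ($i\leq j$). There are at least $\delta(\lambda)^{-1}$ such products, and they distort $\|\cdot\|_\lambda$ by a bounded factor. So, after adjusting the constants, each good soluble $h$ yields $\gg\delta(\lambda)^{-1}$ pairs satisfying (\ref{heights}). Each pair comes from $O(1)$ forms $h$.

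Let $I_j$ be the span of $f_1,\dots,f_j$. For $J\subset\{1,\dots,n\}$, the {\it Schubert cell} of $J$ consists of the Lagrangians $W$ with $\dim(W\cap I_j)=\#(J\cap[1,j])$ for all $j$. It contains the coordinate Lagrangian $W_J$ spanned by the $f_j$ with $j\in J$ and the $f_j^*$ with $j\notin J$. The cell of $J=\emptyset$ consists of the graphs $\Gamma(X)$.

Let $M(H,\lambda,J_0,J)$ be $\delta(\lambda)$ times the number of the pairs just obtained for which $W_0$ lies in the cell of $J_0$ and $W$ lies in the cell of $J$. We have shown that
\begin{equation}\label{total}
\#\{\mbox{good soluble }h\}\ll\sum_{H,\lambda,J_0,J}M(H,\lambda,J_0,J).
\end{equation}
The same holds if we restrict $d$ on the left and $H$ correspondingly on the right.

Put $\phi_j(a)=a(n+1+a-j)$.

\begin{lemma}\label{cell}
Let $E$ be $\Q$ or $F$, let $m=[E:\Q]$, and let $a_j=\#(J\cap[1,j])$. The number of Lagrangians over $E$ in the cell of $J$ with $\Ht_\lambda\leq H$ is
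$$\ll H^{n+1}\prod_{j=1}^n(\lambda_j/\lambda_{j+1})^{-m\phi_j(a_j)}.$$
It is zero unless $H\gg\Ht_\lambda(W_J)$. If $J\neq\emptyset$, the bound may be multiplied by $(\Ht_\lambda(W_J)/H)^{1/2}$.
\end{lemma}

\begin{proof}
The cell is a simply transitive orbit, through $W_J$, of a vector group $U_J$. This group is generated by the roots $f_j^*\mapsto f_i$ with $i\leq j$ both outside $J$, and the roots $f_j\mapsto f_i$ with $i\notin J$, $j\in J$, $i<j$. Let $\omega_J$ be the coordinate Pl\"ucker vector of $W_J$. The height of $u\omega_J$ is a product of local norms, so it makes sense for adelic $u\in U_J({\mathbb A}_E)$.

There is a compact fundamental domain for $U_J(E)$ in $U_J({\mathbb A}_E)$ that is integral at all finite places. Its elements move basis vectors only by bounded multiples of basis vectors that are no longer. They therefore change $\Ht_\lambda$ by a factor bounded independently of $\lambda$. So, up to a constant factor and bounded changes in $H$, the number to be estimated is the volume of
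$$\{u\in U_J({\mathbb A}_E):\Ht_\lambda(u\omega_J)\leq H\}.$$

Write $v_J(H)$ for this volume when all $\lambda_i=1$. It vanishes for $H<1$. The anticanonical bundle of the Lagrangian Grassmannian is the $(n+1)$st power of the Pl\"ucker bundle. By Franke, Manin, and Tschinkel~\cite{FMT}, this variety has $O(H^{n+1})$ points over $E$ of height at most $H$. Hence $v_J(H)\ll H^{n+1}$.

The integral of $\Ht(u\omega_J)^{-s}$ over $U_J({\mathbb A}_E)$ is a standard intertwining integral. By the Gindikin--Karpelevich formula~\cite{Langlands}, it converges when certain numbers attached to the roots of the cell all exceed $1$. For the open cell these numbers are $s-i$ $(1\leq i\leq n)$ and $2s-i-j$ $(1\leq i<j\leq n)$. Any other cell involves only some of them, and omits the number $s-n$ attached to the highest root. For $J\neq\emptyset$ the integral thus converges when $s>n$, and so $v_J(H)\ll H^{n+1/2}$.

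For general $\lambda$, conjugation by ${\rm diag}(\lambda_i,\lambda_i^{-1})$ at the infinite places shows that the volume equals
$$v_J\bigl(H/\Ht_\lambda(W_J)\bigr)\prod_{\substack{i\leq j\\ i,j\notin J}}(\lambda_i\lambda_j)^{-m}\prod_{\substack{i<j\\ i\notin J,\ j\in J}}(\lambda_j/\lambda_i)^m,$$
where $\Ht_\lambda(W_J)=\prod_{j\in J}\lambda_j^m\prod_{j\notin J}\lambda_j^{-m}$. Insert the bound $v_J(x)\ll x^{n+1}$, and write $a=a_j$. The exponents of $\lambda_1,\dots,\lambda_j$ then add up to $m$ times
$$(n+1)(j-2a)-(j-a)(n-\#J+1)-(j-a)(\#J-a)=-\phi_j(a).$$
This is the stated bound. The sharper bound for $v_J$ gives the last assertion.
\end{proof}

We say that $(J_0,J)$ has {\it type I} if $\#J_0=n$, so that $W_0=I_n$. It has {\it type II} if $\#J_0=k$ and $\#J=k-1$. Otherwise it is {\it ordinary}.

\begin{theorem}\label{cusp}
In the ordinary case we have $M(H,\lambda,J_0,J)\ll t^{n+1}\lambda_1$. In type II we have
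$$\sum_\lambda M(H,\lambda,J_0,J)\ll t^{n+1}(t^3/H^2)^{-1/(12n)}.$$
\end{theorem}

\begin{proof}
Fix $j$, and let $a=\dim(W\cap I_j)$ and $a_0=\dim(W_0\cap I_j)$. Applying Lemma~\ref{cell} to $W_0$ and to $W$, we obtain
\begin{equation}\label{exponents}
M(H,\lambda,J_0,J)\ll t^{n+1}\prod_{j=1}^n(\lambda_j/\lambda_{j+1})^{c_j},\qquad c_j=j(2n+1-j)-\phi_j(a_0)-3\phi_j(a).
\end{equation}
The conjugates of $W$ also meet $I_j$ in dimension $a$. Transversality shows that $b=j-2a$ is nonnegative and that $a_0\leq(j+b)/2$. By Theorem~\ref{construct}(d), this inequality is strict when $b=0$.

If $a_0=(j+b)/2$, substitution gives
$$c_j=b(n+1-b)-j.$$
Any smaller value of $a_0$ increases $c_j$ by at least $n+b$. Since $b(n+1-b)\geq n$ for $1\leq b\leq n$, we always have $c_j\geq n-j$. For $j=n$ the number $b$ is odd, and $c_n\geq1$ unless $a_0=(n+b)/2$ with $b=n$ or $b=1$. These two cases are types I and II. So (\ref{exponents}) is $O(t^{n+1}\lambda_1)$ in the ordinary case. In every case it is $O(t^{n+1}/\mu)$, where $\mu=\lambda_n/\lambda_1$.

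In type II both $J_0$ and $J$ are nonempty. Lemma~\ref{cell} then provides a further factor $(xy)^{-1/2}$, where
$$x=\frac{t/H}{\Ht_\lambda(W_{J_0})}\gg1,\qquad y=\frac H{\Ht_\lambda(W_J)}\gg1,$$
the two heights being taken over $\Q$ and $F$ respectively. They are at most $\lambda_n\mu^n$ and $\lambda_n^{-3}\mu^{3n}$. Hence $x^3y\geq t^3H^{-2}\mu^{-6n}$, and
$$\mu^{-1}(xy)^{-1/2}\ll\mu^{-1}x^{-1/4}(x^3y)^{-1/(12n)}\leq\mu^{-1/2}x^{-1/4}(t^3/H^2)^{-1/(12n)}.$$
For fixed ratios $\lambda_i/\lambda_n$, the number $x$ is proportional to $\lambda_n^{-1}$, so the sum of $x^{-1/4}$ over $\lambda_n$ is bounded. The sum of $\mu^{-1/2}$ over the ratios converges.
\end{proof}

\section{Sieving the Lagrangian Grassmannian saves a power of the logarithm}

Let $E$ again be $\Q$ or $F$, of degree $m$. Write $\psi(q)=\prod_{p\mid q}(1+1/p)^C$, where the constant $C$ may change from one occurrence to the next. All such functions have bounded mean over the norms of the ideals of $E$.

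Let $a(\fa)$ be the number of classes in $\Sym_n(E)/\Sym_n(\OO_E)$ with denominator $\fa$. This function is multiplicative. Its generating series at a prime of norm $q$ is the Siegel series of the zero matrix (see \cite{Shimura}), namely
$$\sum_{j\geq0}a(\fp^j)q^{-js}=\frac{1-q^{-s}}{1-q^{n-s}}\prod_{i=1}^{k-1}\frac{1-q^{2i-2s}}{1-q^{2n-2i+1-2s}}.$$
Expanding in powers of $q^{n-s}$ gives
\begin{equation}\label{siegel}
a(\fa)\ll\psi(\Nm\fa)\,\Nm\fa^n.
\end{equation}

Fix $\kappa>0$ and a positive integer $q_0$. Suppose that to each ideal $\fa$ there are attached $O(1)$ systems $(\Omega_p)$, indexed by the large primes $p\nmid q_0\Nm\fa$, where $\Omega_p\subset\Sym_n(\OO_E/p)$ has density $\kappa\,r(p)/p+O(p^{-3/2})$. Call $X\in\Sym_n(E)$ {\it sifted} if it avoids all the sets $\Omega_p$ of one of the systems attached to $\fD(X)$.

\begin{theorem}\label{sieve}
Put $D=H(\lambda_1\cdots\lambda_n)^m$, and consider the $X\in\Sym_n(E)$ with $\Ht_\lambda(\Gamma(X))\leq H$. There are none unless $D\geq1$. The following bounds are uniform in $\lambda$ and $q_0$.
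\begin{itemize}
\item[{\rm(a)}] The sum of $\psi(\Nm\fD(X))$ over all these $X$ is $O(H^{n+1})$.
\item[{\rm(b)}] The number of sifted $X$ is $\ll\psi(q_0)H^{n+1}(\log2D)^{-\kappa}$.
\item[{\rm(c)}] Restrict the $X$ of each denominator $\fa$ to $O(2^{-\nu(\fa)}\Nm\fa^n)$ classes modulo $\Sym_n(\OO_E)$. The number of sifted $X$ is then $\ll\psi(q_0)H^{n+1}(\log2D)^{-1/2}(\log(2/\lambda_n))^{-\kappa}$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\widetilde X=(\lambda_i\lambda_jX_{ij})$ and $\Theta(X)=\prod_\sigma\det(1+\sigma\widetilde X\,\overline{\sigma\widetilde X})^{1/2}\geq1$. The height condition reads $\Nm\fD(X)\,\Theta(X)\leq D$.

Use a $\Z$-basis of $\OO_E$ to identify $\Sym_n(\OO_E)$ with $\Z^N$. Tile $\R^N$ by boxes whose sides in the entry $X_{ij}$ have the integer length $(\lambda_i\lambda_j)^{-1}$. Each box has volume ${\mathcal V}=(H/D)^{n+1}$, and contains ${\mathcal V}$ points of each class modulo $\Z^N$. On a box $b$, the function $\Theta$ stays within a bounded factor of its infimum $\Theta_b$. The archimedean intertwining integral converges for $s>n$, so $\sum_b\Theta_b^{-n-1/2}\ll1$.

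It therefore suffices to prove the three bounds for the $X$ in one box with $\Nm\fD(X)\leq D$, with ${\mathcal V}D^{n+1}$ in place of $H^{n+1}$ and with $D\geq1$ arbitrary. Indeed, we may then replace $D$ by $D/\Theta_b$ and sum over $b$, treating $\Theta_b\leq\sqrt D$ and $\Theta_b>\sqrt D$ separately. Part (a) now follows from (\ref{siegel}).

The large sieve in $\Z^N$ (see \cite[Chapter~12]{SerreMW}) states that a cube of side $Z\geq1$ contains $O(Z^N/G)$ points avoiding sets of residues of densities $\varpi_p$. Here $G$ is the sum of $\prod_{p\mid j}\varpi_p/(1-\varpi_p)$ over the squarefree $j\leq\sqrt Z$. For one of our systems, the usual lower bound for $G$ shows that the number of such points is
\begin{equation}\label{large}
\ll Z^N\psi(q_0\Nm\fa)(\log2Z)^{-\kappa}.
\end{equation}
For (c), apply (\ref{large}) to each class separately, with $Z=\lambda_n^{-2}$. Then use
$$\sum_{\Nm\fa\leq D}2^{-\nu(\fa)}\psi(\Nm\fa)\ll D(\log2D)^{-1/2}.$$

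For (b) the box may be too small for this, so we group the classes into lattices. Let $\epsilon>0$ be a small constant. We first discard the classes $X$ for which ${\rm tr}(TX)\in\OO_E$ for some nonzero $T\in\Sym_n(\OO_E)$ of size at most $D^\epsilon$.

To count them, write $\fD(X)=\fa_1\fa_2$ with $\fa_1$ squarefree, $\fa_2$ squarefull, and the two coprime. Only $O(D^{3/4})$ denominators have $\Nm\fa_1\leq\sqrt D$. Consider any other denominator, and fix $T$. At each $\fp\mid\fa_1$, the residue of $X$ is a multiple of $vv^{\rm T}$ for some nonzero vector $v$, and we need $v^{\rm T}Tv\equiv0\pmod\fp$. Unless $\fp\mid2T$, this holds for a proportion at most $2/\Nm\fp$ of the residues. There are $O(D^{N\epsilon})$ matrices $T$. For small $\epsilon$, (\ref{siegel}) thus shows that we discard $O(D^{n+4/5})$ classes in all, which is acceptable.

Let $X$ be a remaining class, with denominator $\fa$, and let ${\mathcal L}=\OO_EX+\Sym_n(\OO_E)$. A fixed multiple of any vector in the dual lattice of ${\mathcal L}$ is a matrix $T\in\Sym_n(\OO_E)$ with ${\rm tr}(TX)\in\OO_E$. So every nonzero dual vector has length $\gg D^\epsilon$. By transference, ${\mathcal L}$ has a basis of vectors of length $O(D^{-\epsilon})$.

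Let $i$ be the index of $\Sym_n(\OO_E)$ in ${\mathcal L}$, and let $Z=\lceil D^\epsilon\rceil$. A cube of side $Z$ in the coordinates of this basis has bounded diameter. As all sides of our box are at least $1$, the box is covered by $O(i{\mathcal V}Z^{-N})$ such cubes. For $p\nmid\Nm\fa$ we have ${\mathcal L}/p{\mathcal L}=\Sym_n(\OO_E/p)$. By (\ref{large}), the box therefore contains
$$\ll i\,{\mathcal V}\,\psi(q_0\Nm\fa)(\log2D)^{-\kappa}$$
sifted points of ${\mathcal L}$ with denominator $\fa$.

The cyclic module ${\mathcal L}/\Sym_n(\OO_E)$ has at least $i/\psi(\Nm\fa)$ generators. They all have denominator $\fa$ and all give the same lattice. So the sum of $i$ over the lattices arising from the denominator $\fa$ is at most $a(\fa)\psi(\Nm\fa)$. Summing over $\fa$ with (\ref{siegel}) proves (b).
\end{proof}

\section{Almost none of the curves have a rational point, and a positive proportion are locally soluble (Proofs of Theorems \ref{main} and \ref{main2})}

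By Lemma~\ref{good}, Theorem~\ref{main} will follow if we show, for each fixed $L$, that there are $o(t^{n+1})$ good soluble forms. Let $K$ be large. By Lemma~\ref{smalld} we may ignore the solutions with $d'\leq K$. We thus estimate the sum (\ref{total}) over the $H$ with $t^3/H^2\gg K$. Implied constants are independent of $K$ unless we say otherwise.

\medskip\noindent{\bf Type II.}
By Theorem~\ref{cusp}, these terms contribute $O(t^{n+1}K^{-1/(12n)})$.

\medskip\noindent{\bf Type I.}
Here $W_0=I_n$, so $\lambda_1\cdots\lambda_n\asymp t/H$ by (\ref{heights}). In particular $t\ll H\ll t^{3/2}$. With $\mu=\lambda_n/\lambda_1$, we have
$$\delta(\lambda)\ll\mu^{-1}(t/H)^{n+1},\qquad\log(2+H/t)\ll\log(2/\lambda_n)\log2\mu.$$
Apply Theorem~\ref{sieve}(c) with $E=F$. We use Lemma~\ref{poles} and condition (A), so that $\kappa=3/4$, and we have $D\asymp t^3/H^2$. Summing over $\lambda$ gives
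$$\ll t^{n+1}\bigl(\log(2+t^3/H^2)\bigr)^{-1/2}\bigl(\log(2+H/t)\bigr)^{-3/4}.$$
The sum of this over the powers $H$ of $2$ is $O(t^{n+1}(\log t)^{-1/4})$.

\medskip\noindent{\bf Ordinary terms with $H>K$.}
By Theorem~\ref{cusp}, the terms with $\lambda_1<(\log H)^{-4}$ contribute $O(t^{n+1}(\log H)^{-2})$ for each $H$. For the other $\lambda$, the heights of all coordinate Lagrangians over $\Q$ lie between $(\log H)^{-4n}$ and $(\log H)^{4n}$. The last assertion of Lemma~\ref{cell} shows that the terms with $J\neq\emptyset$ then contribute $O(t^{n+1}H^{-1/3})$. So we may assume that $W=\Gamma(X)$. In Theorem~\ref{sieve} we then have $D\gg\sqrt H$.

Suppose first that $t/H\geq(\log t)^{4n+4}$. By Lemma~\ref{cell} again, the terms with $J_0\neq\emptyset$ contribute $O(t^{n+1}(\log H)^{-2})$. So we may assume that $W_0=\Gamma(Y)$. For each $Y$, apply Theorem~\ref{sieve}(b) to $X$ with both conditions (A) and (B), taking $\kappa=5/4$ and $q_0=\Nm\fD(Y)$. Then sum over $Y$ by Theorem~\ref{sieve}(a) with $E=\Q$. We find
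$$M(H,\lambda,\emptyset,\emptyset)\ll\delta(\lambda)\,t^{n+1}(\log H)^{-5/4}.$$
The sum of $\delta(\lambda)$ over $\lambda$ converges. Summing all these estimates over the powers of $2$ exceeding $K$ gives $O(t^{n+1}(\log K)^{-1/4})$.

Suppose next that $t/H<(\log t)^{4n+4}$. Since also $t/H\asymp\Ht_\lambda(W_0)\gg(\log t)^{-4n}$, there are $O(\log\log t)$ possible values of $H$. We count $W_0$ by Lemma~\ref{cell}, and $X$ by Theorem~\ref{sieve}(b) with condition (A) alone. This improves the bound of Theorem~\ref{cusp} to $O(t^{n+1}\lambda_1(\log t)^{-3/4})$. These terms contribute $o(t^{n+1})$.

\medskip\noindent{\bf Ordinary terms with $H\leq K$.}
Let $\epsilon>0$. The terms with $\lambda_1<\epsilon$ contribute $O_K(\epsilon^{1/2}t^{n+1})$. The others involve finitely many $\lambda$, and hence a finite set of Lagrangians $W$ that does not depend on $t$. Fix one such $W$. Rational Lagrangians are Zariski dense and are permuted transitively by $\Sp_{2n}(\Z)$, so there is a symplectic basis of $\Lambda$ in which $W$ is a graph $\Gamma(X)$.

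In this basis $W_0$ has standard height $O(t)$, with a constant depending on $K$ and $\epsilon$. By Lemma~\ref{cell}, there are $o(t^{n+1})$ such $W_0$ that are not graphs. For the graphs $\Gamma(Y)$, apply Theorem~\ref{sieve}(b) with $E=\Q$ and condition (B), so that $\kappa=1/2$. We put the finitely many exceptional primes of Lemma~\ref{density} into $q_0$. Again we get $o(t^{n+1})$. As $\epsilon$ was arbitrary, the ordinary terms with $H\leq K$ contribute $o(t^{n+1})$ for each fixed $K$.

\medskip
Altogether,
$$\limsup_{t\to\infty}\ t^{-(n+1)}\,\#\{\mbox{good soluble }h\}\ll(\log K)^{-1/4}.$$
Letting $K\to\infty$ completes the proof of Theorem~\ref{main}.

\medskip
For Theorem~\ref{main2} it remains to bound the density of locally soluble forms from below. The argument is the standard one of \cite{PS1}. Suppose $p$ is sufficiently large in terms of $g$ and $n$, and $g\nmid h$ modulo $p$. Then $gh$ is not a constant times a square modulo $p$. By Weil's bound it takes a nonzero square value, and Hensel's lemma gives a point over $\Q_p$. The condition $g\nmid h$ has density $1-p^{-3}$. At each of the finitely many other places, including the real one, we require $g(1,0)h(1,0)$ to be a nonzero square. This is a nonempty open condition, and at the real place it holds on an open subset of $B$.

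It follows that the forms in $tB$ that are soluble over $\R$ and over $\Q_p$ for all $p\leq L$ have lower density at least some $c>0$ independent of $L$. If $g\mid h$ modulo a prime $p>L$, then $\rho\in p\OO$. Counting the values of $\rho$ shows that the forms for which this happens have upper density $O(\sum_{p>L}p^{-3})$. This is less than $c/2$ for large $L$, which proves the first assertion of Theorem~\ref{main2}. The second follows from it and Theorem~\ref{main}.

\medskip
Finally we prove Corollary~\ref{cor}. Write $|f|$ for the largest absolute value of a coefficient of $f$. Each form counted there is $f=gh$, with $g$ an irreducible integral cubic, $h$ integral, and $|g||h|\asymp|f|$. For $G\geq1$, the number of nonzero such $f$ with $|f|\leq t$ and $|g|>G$ is
$$\ll\sum_{j\geq0}(2^jG)^4\bigl(t/(2^jG)\bigr)^{n+1}\ll t^{n+1}G^{3-n},$$
since $n\geq5$. Apply Theorem~\ref{main} to the finitely many $g$ with $|g|\leq G$, and let $G\to\infty$. We see that there are $O(t^{n+1})$ forms $f$ in all, of which $o(t^{n+1})$ are soluble. By Theorem~\ref{main2}, the multiples of a single $g$ already include $\gg t^{n+1}$ locally soluble forms. The corollary follows.

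\end{document}
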